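\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{dfprop}[theorem]{Definition-Proposition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{example}[theorem]{Example}
\newtheorem{examples}[theorem]{Examples}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\OD}{\Omega^{\mathrm{Dir}}}
\newcommand{\ODc}{\Omega^{\mathrm{Dir},c}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Dom}{Dom}

\title{Dirac operators and a bordism theorem for stratified pseudomanifolds}
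\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the bordism groups of stratified spin pseudomanifolds of arbitrary depth, equipped with iterated wedge metrics that satisfy the geometric Witt condition. The $K$-homology class of the Dirac operator is a complete bordism invariant, and it identifies this bordism theory with connective real $K$-homology, with no prime inverted. Spin$^c$ pseudomanifolds give connective complex $K$-homology in the same way. This is an integral counterpart of Siegel's theorem that Witt spaces are cycles for $KO$-homology at odd primes. The main step is to show that a singular space of index zero loses all its harmonic spinors when suitable thin handles are attached to its regular part.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $M$ be a closed spin manifold of dimension $n$. The kernel of its Clifford linear Dirac operator is a graded Clifford module, whose class $\alpha(M)\in KO_n(\pt)$ is the \emph{index} of $M$. The operator also has a $K$-homology class, and for every space $Y$ this gives a homomorphism
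\begin{equation}\label{eq.smooth}
 \Omega^{\mathrm{spin}}_n(Y)\longrightarrow ko_n(Y)
\end{equation}
from spin bordism to connective real $K$-homology.

Bordism invariance was the basis of the first proof of the Atiyah--Singer theorem \cite{Pa}: once the bordism groups are known, an index formula only has to be tested on generators. The map \eqref{eq.smooth} is, however, neither injective nor surjective in general. To obtain $K$-homology from smooth manifolds one must add vector bundles and further relations, as Baum and Douglas do \cite{BD,BHS}, or alter spin bordism algebraically \cite{HH,KS}.

Index theory has since been extended to singular spaces, starting with Cheeger \cite{Ch} for the signature operator and Chou \cite{Chou} for the Dirac operator. Debord, Lescure and Nistor \cite{DLN} carried the embedding proof of the index theorem over to isolated conical singularities. They used the $K$-duality of \cite{DL1}, which holds for general stratifications \cite{DL2}. Albin and Gell-Redman \cite{AG1,AG2} carried over the heat equation proof, in any depth. In this analysis the Dirac operator is usually subject to the \emph{geometric Witt condition}, which asks that the Dirac operators of the links have no small eigenvalues. Botvinnik, Piazza and Rosenberg \cite[\S2.4]{BPR} considered bordisms satisfying this condition in depth one and proved that they preserve the index. To our knowledge the corresponding bordism theory, on which a bordism proof would rest, has not been computed.

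The same question has a topological history. Sullivan \cite{Su} proposed to describe homology theories, and $K$-homology in particular, by cycles with prescribed singularities. Baas--Sullivan theory \cite{Ba} does this for complex $K$-homology, after a choice of generators of the complex bordism ring. For real $K$-homology, Siegel \cite{Si} found a natural class of cycles, the Witt spaces, and proved that their bordism theory is $ko$ \emph{once $2$ is inverted}. The restriction is essential. Witt bordism is a module over oriented bordism, so at the prime $2$ it is a sum of ordinary homology theories.

In this paper we show that the Dirac operator gives a natural class of cycles at all primes. We call \emph{Dirac space} a stratified pseudomanifold whose regular part is spin and carries an iterated wedge metric for which the Dirac operator of every link has no spectrum in $[-\frac12,\frac12]$. The depth is arbitrary, the link bundles may be curved, and the metrics of the links may vary along the strata (Definition \ref{def.witt}). Let $\OD_n(Y)$ be the bordism group of compact $n$-dimensional Dirac spaces mapped to $Y$. Our main result, Theorem \ref{thm.main}, is that the analytical index is an isomorphism of homology theories
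\begin{equation*}
 \Ind:\OD_n(Y)\overset{\simeq}{\longrightarrow} ko_n(Y).
\end{equation*}
With spin$^c$ structures one obtains $ku_n(Y)$ (Theorem \ref{thm.complex}). Thus every connective $K$-homology class is the class of the untwisted Dirac operator of a singular space, and that space is unique up to bordism. The proof has three ingredients.\smallskip

\noindent $\bullet$ Dirac spaces are stable under products with manifolds and under taking regular level sets. This makes $\OD_*$ a homology theory.

\noindent $\bullet$ The Dirac operator of a compact Dirac space $X$ is essentially self-adjoint and defines a class in $KO_n(X)$. For dimension reasons this class has a unique connective lift.

\noindent $\bullet$ If the index of $X$ vanishes, then finitely many thin handles attached to the regular part make the Dirac operator invertible. The cone on the resulting space is a Dirac space, so $X$ bounds.\smallskip

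The third point is the heart of the matter. The plan of killing a kernel by surgery and then taking a cone is Siegel's, who applied it to middle intersection homology. For smooth connected manifolds, Ammann, Dahl and Humbert \cite{ADH1,ADH2} proved that the kernel can be made as small as the index allows by a change of metric. Their approach goes through known generators of smooth spin bordism. We have no such generators at our disposal, so we compute directly the first order effect of a handle on harmonic spinors. The idea that a thin handle acts as an interaction between its two feet is classical for Riemann surfaces \cite{Fay}.

Several consequences are drawn at the end. An odd multiple of any Dirac space is bordant to a smooth manifold, so a bordism invariant index formula needs to be checked only in the smooth case. The group of noncommutative symbols of \cite{DLN} is a bordism group. We also show that non-isolated singularities are needed in the theorem, and explain why the condition on the links involves the metric.

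Dirac spaces are introduced in Section \ref{sec1} and their Dirac operators are studied in Section \ref{sec2}. Sections \ref{sec3} and \ref{sec4} construct the bordism theory and the analytical index. Section \ref{sec5} treats handles. The main theorem and its consequences are in Section \ref{sec6}.

\section{Cones and Dirac spaces}\label{sec1}

Manifolds are smooth and second countable, and a spin structure includes an orientation. As in Kreck's theory of stratifolds \cite{Kr}, we encode a stratification by the sheaf of functions that are constant in the cone directions.

\subsection{Controlled spaces}
A \emph{controlled space} of dimension $n$ consists of
\begin{itemize}
\item a locally compact, second countable Hausdorff space $X$;
\item a dense open subset $X^\circ$ which is a spin $n$-manifold;
\item a sheaf $\cC_X$ of continuous real functions, called \emph{controlled}, which over $X^\circ$ is the sheaf of smooth functions.
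\end{itemize}
Points outside $X^\circ$ are \emph{singular}. Isomorphisms preserve all these data, and $-X$ denotes $X$ with the opposite spin structure.

If $V$ is a spin manifold, $V\times X$ is a controlled space with regular part $V\times X^\circ$. Its controlled functions are locally of the form $H(v,\varphi_1(x),\dots,\varphi_k(x))$, with $H$ smooth and the $\varphi_i$ controlled.

If $L$ is a nonempty compact controlled space of dimension at least $1$, its \emph{cone} is
\begin{equation*}
 cL=[0,\infty)\times L\,/\,\{0\}\times L .
\end{equation*}
Away from the vertex $o$ it is the product $(0,\infty)\times L$. The vertex is singular, and a germ at $o$ is controlled when it is constant. We write $r$ for the radial coordinate and $c_\eps L=\{r<\eps\}$.

A \emph{chart} at a singular point $x$ is an isomorphism of a neighborhood of $x$ onto $U\times c_\eps L$, with $U$ a spin manifold, that sends $x$ into the \emph{axis} $U\times\{o\}$. We call $L$ the \emph{link}. The controlled germs at $x$ are exactly the pull-backs of smooth germs on $U$.

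\subsection{Wedge metrics and the Witt condition}
We say that a Riemannian spin manifold is \emph{gapped} if there is $\lambda>\frac12$ such that its Dirac operator satisfies $\|D\psi\|\ge\lambda\|\psi\|$ for all compactly supported smooth spinors. Since links vary along the strata, metrics have to be defined in families. The definition is by induction on $\dim X$.

\begin{definition}\label{def.witt}
Let $X$ be a controlled space and $V$ a manifold. A \emph{Witt family} on $X$ over $V$ is a smooth positive semidefinite symmetric $2$-tensor $\gamma$ on $V\times X^\circ$ with the following two properties.
\begin{enumerate}[\rm (i)]
\item Its restriction $\gamma|_v$ to each $\{v\}\times X^\circ$ is definite.
\item For each $v\in V$ and each singular point $x$, there are a neighborhood $V_0$ of $v$ and a chart $U\times c_\eps L$ at $x$ in which
\begin{equation}\label{eq.wedge}
 \gamma=\gamma_U+f^2\,(dr^2+r^2\gamma_L).
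\end{equation}
Here $\gamma_U$ is a Witt family on the manifold $U$ over $V_0$, $f$ is a positive smooth function on $V_0\times U$, and $\gamma_L$ is a Witt family on $L$ over $V_0\times U$ such that $(L^\circ,\gamma_L|_w)$ is gapped for all $w\in V_0\times U$.
\end{enumerate}
A Witt family over a point is a \emph{Witt metric}. A \emph{Dirac space} is a controlled space with a Witt metric $g$.
\end{definition}

Witt families pull back under smooth maps $V'\to V$. In particular each link, with any of the metrics $\gamma_L|_w$, is a compact gapped Dirac space.

\begin{examples}
(i) Riemannian spin manifolds are Dirac spaces. In dimensions $0$ and $1$ there are no others.

(ii) Let $M$ be a spin manifold whose boundary is the total space of a bundle $\phi:\pa M\to B$ with closed fibers of positive dimension. Choose any connection, and any vertical metric $g_{\pa M/B}$ with gapped fibers. Coning off the fibers with the metric $\phi^*g_B+dr^2+r^2g_{\pa M/B}$ gives a Dirac space. When $B$ is finite, it is a conical pseudomanifold in the sense of \cite{DLN}.
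\end{examples}

\begin{lemma}\label{lem.prod}
Let $(X,g)$ be a Dirac space.
\begin{enumerate}[\rm (i)]
\item If $(V,g_V)$ is a Riemannian spin manifold and $h$ is a positive smooth function on $V$, then $(V\times X,\ g_V+h^2g)$ is a Dirac space.
\item If $X$ is compact, nonempty, gapped and of positive dimension, then $(cX,\ dr^2+r^2g)$ is a Dirac space.
\end{enumerate}
\end{lemma}

\begin{proof}
In the chart $(V\times U)\times c_\eps L$ we have
\[
 g_V+h^2g=(g_V+h^2\gamma_U)+(hf)^2(dr^2+r^2\gamma_L),
\]
which proves (i). In (ii), condition \eqref{eq.wedge} is clear at the vertex, and elsewhere it follows from (i).
\end{proof}

\begin{remarks}\label{rem.elem}
Let $X$ be a Dirac space of dimension $n$.
\begin{enumerate}[(i)]
\item Products of a bump function on $U$ with a function of $r$ that is constant near $0$ are controlled. So there are controlled partitions of unity, and compactly supported controlled functions are dense in $C_0(X)$. By \eqref{eq.wedge}, the differential of a controlled function is bounded near every point of $X$.
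\item Count $X^\circ$ as an axis. Then $X$ is covered by countably many axes of charts. This follows by induction, since charts of $L$ give charts of $U\times(0,\eps)\times L$. Hence $X$ has covering dimension $n$, and its singular set has dimension at most $n-2$.
\item $X$ is locally contractible. So if $X$ is compact, it is a finite dimensional ANR. It then has the homotopy type of a finite complex \cite{We} and no homology above degree $n$. By induction, $X^\circ$ then has finitely many components.
\end{enumerate}
\end{remarks}

\subsection{Level sets}
A controlled function $\varphi$ is \emph{regular} at $x$ if its restriction to the axis through $x$ has nonzero differential at $x$. This means that $\varphi-\varphi(x)$ is not in the square of the maximal ideal of $\cC_{X,x}$, so it does not depend on the chart. By Sard's theorem and Remark \ref{rem.elem}(ii), almost all values of $\varphi$ are regular.

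\begin{lemma}\label{lem.level}
A regular level set $Z$ of a controlled function on a Dirac space is a Dirac space, for the restricted functions and the induced metric and spin structure.
\end{lemma}

\begin{proof}
In a small chart at a singular point of $Z$, the function comes from a submersion $U\to\RR$. So $Z=U_0\times c_\eps L$ for a hypersurface $U_0\subset U$. The induced metric is \eqref{eq.wedge} with $\gamma_U$, $f$ and $\gamma_L$ pulled back to $U_0$.
\end{proof}

\section{The Dirac operator of a Dirac space}\label{sec2}

We use the Clifford linear formalism of \cite[II.7]{LM}, with $e_i^2=-1$. The spinor bundle of $X^\circ$ has fiber $\Cl_n$. Tangent vectors act on the left, and $\Cl_n$ acts on the right. The Dirac operator $D$ is odd, symmetric and $\Cl_n$-linear. Let $D_{\min}$ be its closure on $C_c^\infty(X^\circ)$ and $D_{\max}=D_{\min}^*$.

For $x\in X^\circ$, let $d_X(x)$ be the minimum of $1$ and of the infimum of the lengths of paths in $X^\circ$ that start at $x$ and tend to a singular point. We call $X$ \emph{complete} if it has a proper controlled function with bounded differential. Compact Dirac spaces are complete.

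Results like the following are proved in \cite{AG2,HLV} for closely related classes of metrics. We give a proof adapted to Definition \ref{def.witt}.

\begin{theorem}\label{thm.analysis}
Let $X$ be a Dirac space and $\varphi$ a controlled function with compact support.
\begin{enumerate}[\rm (i)]
\item There is a constant $C$ such that, for all $\psi\in\Dom D_{\max}$, we have $\varphi\psi\in\Dom D_{\min}$ and
\[
 \|\nabla(\varphi\psi)\|+\|\varphi\psi/d_X\|\le C(\|\psi\|+\|D\psi\|).
\]
\item Multiplication by $\varphi$ is compact from $\Dom D_{\max}$ to $L^2$.
\item If $X$ is complete, then $D_{\min}=D_{\max}$.
\end{enumerate}
\end{theorem}

We argue by induction on $n=\dim X$. In the two lemmas below, the theorem is assumed in dimensions less than $n$.

\subsection{The model operator}

\begin{lemma}\label{lem.model}
Let $L$ be a compact gapped Dirac space of dimension $m$, with $1\le m<n$. Give $\RR^k\times cL$ the product metric $g^0$, and put $\sigma=r\,d_L$. Then $D$ is essentially self-adjoint, and on its domain
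\[
 \|\nabla\psi\|+\|\psi/\sigma\|\le C\|D\psi\| .
\]
\end{lemma}

\begin{proof}
Suppose first that $k=0$. Over $\{1\}\times L^\circ$, the spinor bundle of the cone is the sum of two copies of that of $L^\circ$. Let $H$ be its $L^2$ space and $\widetilde D$ the Dirac operator of $L$ acting on it. Let $\nu$ be Clifford multiplication by $\pa_r$, and put $A=-\nu\widetilde D$. This operator anticommutes with $\nu$. By the induction hypothesis it is essentially self-adjoint with compact resolvent, its eigenvalues satisfy $|\lambda|\ge\lambda_0$ for some $\lambda_0>\frac12$, and
\begin{equation}\label{eq.link}
 \|\nabla^Lw\|+\|w/d_L\|\le C\|Aw\|,\qquad w\in\Dom A.
\end{equation}

Parallel transport along the rays and the substitution $\psi=r^{-m/2}w$ turn $D$ into $\nu(\pa_r+A/r)$ on $L^2((0,\infty),H)$; see \cite{Chou}. Choose an orthonormal basis of $H$ made of pairs $e,\nu e$ with $Ae=\lambda e$ and $\lambda\ge\lambda_0$. On $ae+b\,\nu e$ the operator is
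\[
 D_\lambda=\begin{pmatrix}0&-\pa_r+\lambda/r\\ \pa_r+\lambda/r&0\end{pmatrix}.
\]
Since $r^{-\lambda}$ is not square integrable at $0$, this system is in the limit point case at both ends. So it is essentially self-adjoint on $C_c^\infty(0,\infty)^2$. Each $e$ is a limit of compactly supported smooth spinors in the graph norm of $A$. Thus $D_{\min}$ extends the self-adjoint operator $\bigoplus D_\lambda$, and being symmetric it is equal to it.

For $a,b\in C_c^\infty(0,\infty)$, integration by parts gives
\[
 \|D_\lambda(a,b)\|^2=\|a'\|^2+\lambda(\lambda+1)\|a/r\|^2+\|b'\|^2+\lambda(\lambda-1)\|b/r\|^2 .
\]
By Hardy's inequality, for $0<\kappa<1$ the last two terms have sum at least
\[
 \kappa\|b'\|^2+\big((\lambda-\tfrac12)^2-\tfrac\kappa4\big)\|b/r\|^2 .
\]
Taking $\kappa\le(\lambda_0-\frac12)^2$ and summing over the basis, we get
\[
 \|\pa_rw\|+\|Aw/r\|\le C\|D\psi\| .
\]
In directions tangent to $L$, the connection of the cone is $r^{-1}(\nabla^L+O(1))$. The estimate now follows from \eqref{eq.link}.

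For general $k$, the operator $D$ is the graded tensor sum of the Dirac operators of $\RR^k$ and $cL$. It is essentially self-adjoint on the tensor product of their cores, and
\[
 \|D\psi\|^2=\|\nabla^{\RR^k}\psi\|^2+\|(1\hat\otimes D_{cL})\psi\|^2 .
\]
This reduces the estimate to the case $k=0$.
\end{proof}

\subsection{Freezing the coefficients}
Let $x$ be a singular point of $X$, with a chart in which $g$ has the form \eqref{eq.wedge}. We take $U$ to be a ball in $\RR^k$ with coordinate $u$ centered at $x$. After a linear change of $u$ and a rescaling of $r$, we may assume that $\gamma_U$ is Euclidean at $0$ and that $f(0)=1$. Give $L$ the metric $\gamma_L|_0$, and let $g^0$ and $\sigma$ be as in Lemma \ref{lem.model}.

\begin{lemma}\label{lem.freeze}
Near $x$ we have $\ |g-g^0|+\sigma\,|\nabla^0g|\le C(|u|+r)$, where the norms and the connection are those of $g^0$.
\end{lemma}

\begin{proof}
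We apply Definition \ref{def.witt} repeatedly and use the compactness of the successive links. After shrinking $U$ and $\eps$, this covers $L^\circ$ by finitely many coordinate boxes with the following property. On the corresponding part of the chart there are coordinates $(u_0,r_1,u_1,\dots,r_j,u_j)$, with $u_0=u$ and $r_1=r$, in which
\[
 g=\gamma_0+\sum_{i=1}^j(f_1\cdots f_i)^2\big(\rho_{i-1}^2\,dr_i^2+\rho_i^2\,\gamma_i\big),\qquad \rho_0=1,\quad \rho_i=r_1\cdots r_i .
\]
Each $u_i$ ranges over a ball and each $r_i$ over an interval $(0,\eps_i)$. The function $f_i$ depends on $u_0,\dots,u_{i-1}$. The tensor $\gamma_i$ involves only the variables $u_0,\dots,u_i$, is semidefinite, and is definite along $u_i$. All these data are smooth up to the boundary of the box, and the $f_i$ are positive there.

Consider the frame formed by the fields $\rho_i^{-1}\pa_{u_i}$ and $\rho_{i-1}^{-1}\pa_{r_i}$. In this frame the matrix of $g$ is smooth on the closed box. It is also positive definite there: if a vector has length zero, the terms $\gamma_0,\gamma_1,\dots$ show in turn that its $u_0,u_1,\dots$ components vanish, and the other terms show that its $r_i$ components vanish. The same holds for $g^0$.

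The two matrices agree where $u=0$ and $r=0$, because for $i\ge1$ the entries of $\rho_i^2\gamma_i$ that involve $du_0$ are divisible by $r$. So the matrix of $g-g^0$ is a combination of $r$ and the components of $u$, with coefficients smooth on the closed box.

Put $\rho=\rho_j$. The frame fields send smooth functions to $O(1/\rho)$, and they send $u$ and $r$ to $O(1)$. Their brackets have coefficients $O(1/\rho)$. So the connection coefficients of $g^0$ are $O(1/\rho)$, and
\[
 |g-g^0|\le C(|u|+r),\qquad |\nabla^0g|\le C\big(1+(|u|+r)/\rho\big).
\]
Finally $\sigma\le r$ and $\sigma\le C\rho$. The second inequality is clear if $j=1$. If $j>1$, letting $r_j$ tend to $0$ gives a path of length $O(\rho/r)$ in $L^\circ$ that tends to a singular point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.analysis}]
By a partition of unity, (i) is a local statement, and at regular points it is elliptic regularity. Let $x$ be singular. Choose a cutoff $\chi_\delta(u,r)$ equal to $1$ for $|u|+r\le\delta$, supported in $|u|+r\le2\delta$, with $|d\chi_\delta|\le C/\delta$. The metric $g^\delta=g^0+\chi_\delta(g-g^0)$ on $\RR^k\times cL$ equals $g$ near $x$. By Lemma \ref{lem.freeze},
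\[
 |g^\delta-g^0|+\sigma|\nabla^0g^\delta|\le C\delta .
\]
Identify the spinor bundles of the two metrics as in \cite{BG}, and their $L^2$ spaces by the square root of the ratio of the volume densities. The comparison formula of \cite{BG} (see also \cite[\S2.1]{ADH1}) gives the pointwise bounds
\begin{equation}\label{eq.BG}
 |(D^\delta-D^0)\psi|+|(\nabla^\delta-\nabla^0)\psi|\le C\delta\,\big(|\nabla^0\psi|+|\psi|/\sigma\big).
\end{equation}
Fix a small $\delta$. By Lemma \ref{lem.model} and the Kato--Rellich theorem, $D^\delta$ is essentially self-adjoint and satisfies the estimate of that lemma.

Suppose that $\varphi$ is supported close to $x$ and that $\psi\in\Dom D_{\max}$. Then $\varphi\psi$ lies in the maximal domain of $D^\delta$, hence in the minimal one. Multiplying an approximating sequence by a controlled cutoff shows that $\varphi\psi\in\Dom D_{\min}$.

It remains to see that $d_X\ge c\,\sigma$ near $x$. A path from $(u,r,l)$ to a singular point either leaves the chart, or changes $r$ by a factor $2$, or keeps $r$ within a factor $2$ and projects to a path tending to a singular point of $L$. In each case its length is at least $c\,r\,d_L(l)$. This proves (i).

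In a chart we have $d_X\le Cr$. So for each $\eta>0$, the part of the support of $\varphi$ where $d_X\ge\eta$ is compact in $X^\circ$. Thus (ii) follows from (i) and Rellich's theorem.

For (iii), let $\theta$ be a proper controlled function with bounded differential, and let $\chi\in C_c^\infty(\RR)$ equal $1$ near $0$. If $\psi\in\Dom D_{\max}$, the spinors $\chi(\theta/N)\psi$ lie in $\Dom D_{\min}$ and tend to $\psi$ in the graph norm.
\end{proof}

In particular, on a compact Dirac space $D$ has discrete spectrum, and $\ker D$ consists of all the square integrable harmonic spinors on $X^\circ$.

\section{The bordism theory of Dirac spaces}\label{sec3}

\subsection{Bordisms}
Let $Z$ be a compact Dirac space. A \emph{compact Dirac space with boundary $Z$} is a compact space $W$ containing $Z$, with a structure of Dirac space on
\[
 W_\infty=W\cup_Z\big([0,\infty)\times Z\big)
\]
such that the end extends to an open Riemannian product $(-\eps,\infty)\times Z$. The space $W_\infty$ is complete. Such spaces can be glued along boundary components.

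\begin{definition}
A \emph{cycle} of dimension $n$ in a space $Y$ is a pair $(X,f)$, where $X$ is a compact $n$-dimensional Dirac space and $f:X\to Y$ is continuous. Two cycles are \emph{bordant} if there is a compact Dirac space with boundary $X_1\sqcup-X_0$ over which the two maps extend. The bordism classes form an abelian group under disjoint union, denoted by $\OD_n(Y)$.
\end{definition}

Cylinders show that $\OD_n$ is a homotopy functor. We always arrange that maps are constant along collar lines. A change of metric on a compact subset of $X^\circ$, or a spin surgery in $X^\circ$, produces a Dirac space bordant to $X$. Indeed, the cylinder or the trace can be given a metric that is a product near the boundary and equals $ds^2+g$ outside a compact subset of its regular part.

The next lemma allows us to cut along a level set. Fix a smooth function $\tau:\RR\to\RR$ that vanishes on $[-1,1]$, has positive derivative elsewhere, and equals $t$ for large $|t|$.

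\begin{lemma}\label{lem.cut}
Let $\varphi$ be a controlled function on a Dirac space $X$, with regular level set $Z=\varphi^{-1}(0)$. Then
\[
 X_\tau=\{(t,x)\in\RR\times X\ :\ \tau(t)=\varphi(x)\}
\]
is a Dirac space, and its part $|t|<1$ is the Riemannian product $(-1,1)\times Z$. If $X$ is compact, then $X_\tau$ with its projection to $X$ is bordant to $(X,\mathrm{id})$.
\end{lemma}

\begin{proof}
Choose smooth functions $a,b:\RR\to[0,1]$ such that $a=0$ for $s\le0$, $a=1$ and $b=0$ at $s=1$, and more precisely $a=1$ for $s\ge1$, $b=0$ for $s\le1$ and $b=1$ for $s\ge2$. On the Riemannian product $\RR^2\times X$ consider
\[
 \Psi(s,t,x)=(1-b(s))\,t+b(s)\,\tau(t)-a(s)\,\varphi(x).
\]
We have $\pa_t\Psi>0$ unless $b(s)=1$ and $|t|\le1$. At a zero of $\Psi$ of the latter kind, $a(s)=1$ and $x\in Z$, so $\Psi$ is regular there too. By Lemmas \ref{lem.prod} and \ref{lem.level}, $\Psi^{-1}(0)$ is a Dirac space. It is a cylinder over $X$ for $s\le0$ and a cylinder over $X_\tau$ for $s\ge2$. The description of the part $|t|<1$ is immediate.
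\end{proof}

The halves $t\le0$ and $t\ge0$ of $X_\tau$ are Dirac spaces with boundary $\pm Z$, lying over $\varphi\le0$ and $\varphi\ge0$. We say that they are obtained by \emph{cutting} $X$ along $Z$. A bordism can be cut in the same way if $\varphi$ is locally constant and nonzero near the boundary, and the boundary is then unchanged.

\subsection{The Mayer--Vietoris sequence}
Let $Y=A\cup B$ with $A$ and $B$ open, and let $(X,f)$ be a cycle in $Y$. A controlled function $\varphi:X\to[-1,1]$ is \emph{separating} if it equals $-1$ on $f^{-1}(Y\setminus B)$ and $1$ on $f^{-1}(Y\setminus A)$. Such functions exist by Remark \ref{rem.elem}(i). If $t\in(-1,1)$ is a regular value, then $Z=\varphi^{-1}(t)$ maps to $A\cap B$. We put $\pa[X,f]=[Z,f|_Z]$.

\begin{proposition}\label{prop.MV}
The map $\pa$ is well defined and natural, and the sequence
\[
 \cdots\to\OD_n(A\cap B)\to\OD_n(A)\oplus\OD_n(B)\to\OD_n(Y)\overset{\pa}{\to}\OD_{n-1}(A\cap B)\to\cdots
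\]
is exact.
\end{proposition}

\begin{proof}
We follow the usual argument for bordism theories \cite{Kr}, checking that it stays within our class of spaces.

Let $t_0<t_1$ be two regular values. Choose $\theta(s)$ equal to $t_0$ for $s\le0$, equal to $t_1$ for $s\ge1$, and with $\theta'>0$ in between. The zero set of $\varphi(x)-\theta(s)$ in $\RR\times X$ is regular, and gives a bordism in $A\cap B$ between the two level sets. Next, separating functions on the two ends of a bordism extend to a separating function that is constant along collar lines. A regular level set of this extension is a bordism in $A\cap B$. So $\pa$ is well defined, and naturality is clear.

Consecutive maps have composite zero. Indeed, a cycle in $A$ or in $B$ has a constant separating function, and cutting $X$ shows that $Z$ bounds in $A$ and in $B$. We now check the three converse inclusions.

If a cycle $Z$ in $A\cap B$ bounds $X_A$ in $A$ and $X_B$ in $B$, then $X_A\cup_Z-X_B$ has a separating function that is increasing across the collar of $Z$. Its image under $\pa$ is $[Z]$.

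Suppose that cycles in $A$ and in $B$ are bordant in $Y$. Choose a separating function on the bordism that equals $-1$ near the first cycle and $1$ near the second. Cutting along a regular level set shows that both come from the same cycle in $A\cap B$.

Finally let $\pa[X,f]=0$. By Lemma \ref{lem.cut} we may assume that $X=X_A\cup_Z-X_B$, and $Z$ bounds some $X_C$ in $A\cap B$. Let $P$ be a hexagon, with a metric that is a product near each side and for which three alternate sides have length $1$. Glue $[0,1]\times X_A$, $[0,1]\times X_B$ and $[0,1]\times X_C$ to $P\times Z$ along these sides. By Lemma \ref{lem.prod} the result is a Dirac space with boundary, and it shows that
\[
 [X_A\cup_Z-X_B]=[X_A\cup_Z-X_C]+[X_C\cup_Z-X_B].
\]
The cylinders on $Z$ that this construction inserts are harmless, since the length of a cylinder can be changed by a bordism which is there the product of $Z$ with a surface. The two cycles on the right lie in $A$ and in $B$.
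\end{proof}

\section{The analytical index}\label{sec4}

For a locally compact space $X$, let $KO^{\mathrm{an}}_n(X)$ be the real analytic $K$-homology of $C_0(X)$, defined by graded $\Cl_n$-linear Fredholm modules \cite{HR}. For a compact pair $(W,Z)$, the relative group is $KO^{\mathrm{an}}_n(W\setminus Z)$. On finite CW pairs, and hence on pairs of compact ANRs, this is the homology theory of the spectrum $KO$ \cite{Ka,BHS}.

\begin{proposition}\label{prop.class}
The Dirac operator of a complete $n$-dimensional Dirac space $X$ defines a class $[D_X]\in KO^{\mathrm{an}}_n(X)$. If $O$ is an open subset of two complete Dirac spaces $X$ and $X'$, then $[D_X]$ and $[D_{X'}]$ have the same restriction to $O$.
\end{proposition}

\begin{proof}
A compactly supported controlled function $\varphi$ preserves the domain of $D$ and has bounded commutator with $D$. By Theorem \ref{thm.analysis}, $D$ is self-adjoint and $\varphi(D\pm i)^{-1}$ is compact. By \cite{BJ}, $F=D(1+D^2)^{-1/2}$ defines a Fredholm module.

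The same hypotheses hold for $D\oplus D'$ and the algebra of $2\times2$ matrices of controlled functions with compact support in $O$. So $F\oplus F'$ commutes with the off-diagonal matrices modulo compact operators. It follows that the compressions of $F$ and $F'$ to the $L^2$ spinors over $O$ differ by a locally compact operator. These compressions represent the two restrictions.
\end{proof}

\begin{proposition}\label{prop.boundary}
Let $W$ be a compact $(n+1)$-dimensional Dirac space with boundary $Z$. The boundary map $KO_{n+1}(W,Z)\to KO_n(Z)$ sends the restriction of $[D_{W_\infty}]$ to $\pm[D_Z]$, with a sign depending only on $n$.
\end{proposition}

\begin{proof}
By naturality, the boundary map factors through restriction to the collar $(-\eps,0)\times Z$, followed by the inverse of the suspension isomorphism. By Proposition \ref{prop.class}, we may compute the restriction on $\RR\times Z$. There the Dirac operator is the graded tensor sum of those of $\RR$ and $Z$, so its class is the external product $[D_\RR]\times[D_Z]$ by \cite{BJ}. Up to sign this is the suspension of $[D_Z]$; see \cite[Chapters 9 and 11]{HR}.
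\end{proof}

The cofibers of $ko\to KO$ and of $ku\to KU$ have homotopy only in degrees at most $-2$. By the Atiyah--Hirzebruch spectral sequence, if a finite complex $N$ has no homology above degree $d$, then
\begin{equation}\label{eq.conn}
 ko_j(N)\simeq KO_j(N)\quad\text{and}\quad ku_j(N)\simeq K_j(N)\qquad\text{for } j\ge d-1 .
\end{equation}

\begin{dfprop}\label{dp.ind}
For a compact $n$-dimensional Dirac space $X$, the class $[D_X]$ has a unique lift $[X]_{ko}\in ko_n(X)$. The formula
\[
 \Ind[X,f]=f_*[X]_{ko}
\]
defines a natural homomorphism $\Ind:\OD_n(Y)\to ko_n(Y)$, called the \emph{analytical index}. It commutes up to sign with the Mayer--Vietoris boundary maps.
\end{dfprop}

\begin{proof}
The lift exists and is unique by \eqref{eq.conn} and Remark \ref{rem.elem}(iii). If $X$ bounds $W$, then $[D_X]$ maps to zero in $KO_n(W)$ by Proposition \ref{prop.boundary} and exactness. Since $W$ has dimension $n+1$, \eqref{eq.conn} shows that $[X]_{ko}$ maps to zero in $ko_n(W)$. So $\Ind$ is well defined.

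For the last assertion we may assume, by Lemma \ref{lem.cut}, that $X=X_A\cup_Z-X_B$. The Mayer--Vietoris boundary map of this decomposition is
\[
 KO_n(X)\longrightarrow KO_n(X_A,Z)\longrightarrow KO_{n-1}(Z).
\]
By Propositions \ref{prop.class} and \ref{prop.boundary}, it sends $[D_X]$ to $\pm[D_Z]$. By \eqref{eq.conn} for $Z$, the same holds for the connective lifts. We conclude by applying $f$.
\end{proof}

When $Y$ is a point we write $\alpha(X)\in KO_n(\pt)$ for the index. Under the Atiyah--Bott--Shapiro isomorphism \cite{ABS}, it is the class of the graded $\Cl_n$-module $\ker D$ modulo restrictions of graded $\Cl_{n+1}$-modules \cite[III.10]{LM}.

\section{Handles and harmonic spinors}\label{sec5}

In this section $X$ is a compact Dirac space of dimension $n\ge2$, and $K=\ker D$.

\subsection{Choice of the handle}

\begin{lemma}\label{lem.flat}
There is a metric on $X$, equal to $g$ outside a compact subset of $X^\circ$, which is flat on a ball in each component of $X^\circ$ and whose space of harmonic spinors has dimension at most $\dim K$.
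\end{lemma}

\begin{proof}
Choose a point in each of the finitely many components. In normal coordinates $g$ is Euclidean up to $O(|x|^2)$. Cutting off this error on small balls gives metrics that are flat near the chosen points and tend to $g$ in $C^1$. Under the identifications used for \eqref{eq.BG}, their Dirac operators $D'$ have the same domain as $D$. The interior elliptic estimate gives $\|(D'-D)\psi\|\le\eta(\|D\psi\|+\|\psi\|)$ with $\eta\to0$. As $0$ is at most an isolated point of the spectrum of $D$, the orthogonal projection $\ker D'\to K$ is injective for small $\eta$.
\end{proof}

Assume now that $g$ is flat on such a union of balls $O$. Using oriented Euclidean coordinates on each ball, we view spinors over $O$ as functions with values in $\Cl_n$.

\begin{lemma}\label{lem.points}
Suppose that $\alpha(X)=0$ and $K\ne0$. Then there are $\phi\in K$, distinct points $p,q\in O$, and an odd monomial $u=e_{i_1}\cdots e_{i_{2j+1}}$ such that
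\[
 \langle u\,\phi(q),\phi(p)\rangle\ne0 .
\]
\end{lemma}

\begin{proof}
By the classification of Clifford modules \cite{ABS}, a graded $\Cl_n$-module whose class in $KO_n(\pt)$ is zero extends to a graded $\Cl_{n+1}$-module. The extension can be chosen orthogonal. The product of the new generator with the grading is then an odd, self-adjoint, $\Cl_n$-linear involution $T$ of $K$. Choose $\phi\in K$ with $\langle T\phi,\phi\rangle\ne0$.

The restriction map $R:K\to L^2(O,\Cl_n)$ is even and $\Cl_n$-linear. It is injective by unique continuation \cite[Theorem 8.2]{BW}, because $O$ meets every component of $X^\circ$. Put $G=R^*R$ and
\[
 T'=R\,G^{-1}TG^{-1}R^*,\qquad\text{so that}\qquad R^*T'R=T .
\]
The operator $T'$ has finite rank and a smooth integral kernel. This kernel is odd and commutes with right multiplications, so it is left multiplication by an odd element $k(x,y)$ of $\Cl_n$. Therefore
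\[
 0\ne\langle T\phi,\phi\rangle=\iint_{O\times O}\langle k(x,y)\phi(y),\phi(x)\rangle\,dx\,dy .
\]
The integrand is nonzero at some point $(p,q)$ off the diagonal. It remains to expand $k(p,q)$ in odd monomials.
\end{proof}

\subsection{The effect of the handle}
Let $p,q,u,\phi$ be as in Lemma \ref{lem.points}. Take Euclidean coordinates $x$ and $y$, centered at $p$ and $q$, on disjoint balls of radius $2\delta$ in $O$. Write $\hat x=x/|x|$.

The map $S(x)=-u^{-1}xu$ is a product of an odd number of reflections. For $0<\eps<\delta$, the map
\[
 y=J(x)=\eps^2\,S(x)/|x|^2
\]
is thus an orientation preserving conformal map from the annulus $\eps^2/\delta<|x|<\delta$ onto the annulus $\eps^2/\delta<|y|<\delta$. Its differential is
\[
 dJ_x(v)=(\eps/|x|)^2\;s^{-1}vs,\qquad s=\hat x\,u\in\mathrm{Spin}(n).
\]

Remove from $X$ the two closed balls of radius $\eps^2/\delta$. Identify the two annuli by $J$, and their spin structures by $s$. Give the resulting space $X_\eps$ a metric in the induced conformal class that equals $g$ outside the annulus.

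The space $X_\eps$ is obtained by a $0$-surgery in $X^\circ$. The two lifts $\pm s$ of the differential correspond to the two ways of gluing the spin structure of the handle in the trace. So $X_\eps$ is a Dirac space bordant to $X$.

\begin{proposition}\label{prop.handle}
For small $\eps$, we have $\dim\ker D_{X_\eps}<\dim K$.
\end{proposition}

\begin{proof}
By conformal covariance of the Dirac operator \cite{Hi}, an element of $\ker D_{X_\eps}$ amounts to a square integrable $g$-harmonic spinor $\psi$ on the complement of the two removed balls, whose restrictions $\psi_p,\psi_q$ to the annuli satisfy
\begin{equation}\label{eq.glue}
 \psi_p(x)=\eps^{n-1}|x|^{1-n}\,\hat x\,u\,\psi_q(Jx).
\end{equation}
Since $(\hat xu)^{-1}=\hat y\,u^{-1}$, this can also be written
\begin{equation}\label{eq.glue2}
 \psi_q(y)=\eps^{n-1}|y|^{1-n}\,\hat y\,u^{-1}\psi_p(J^{-1}y).
\end{equation}

\emph{Step 1: Laurent decomposition.} By the Cauchy formula for the Euclidean Dirac operator \cite{BDS}, there is a unique decomposition $\psi_p=\psi_p^++\psi_p^-$ in which $\psi_p^+$ is harmonic for $|x|<\delta$, while $\psi_p^-$ is harmonic for $|x|>\eps^2/\delta$ and is $O(|x|^{1-n})$ at infinity. We decompose $\psi_q$ in the same way.

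The transformation on the right of \eqref{eq.glue} preserves harmonic spinors and exchanges the two kinds of terms. Indeed, it sends $\psi_q^+$ to a spinor that is $O(|x|^{1-n})$ at infinity. It sends $\psi_q^-$ to a spinor that is bounded near $0$, and so extends across $0$. By uniqueness,
\begin{equation}\label{eq.minus}
\begin{aligned}
 \psi_p^-(x)&=\eps^{n-1}|x|^{1-n}\,\hat x\,u\,\psi_q^+(Jx),\\
 \psi_q^-(y)&=\eps^{n-1}|y|^{1-n}\,\hat y\,u^{-1}\psi_p^+(J^{-1}y).
\end{aligned}
\end{equation}

\emph{Step 2: comparison with $K$.} Let $\beta(t)$ be a smooth function equal to $1$ for $t\le\delta/2$ and to $0$ for $t\ge 3\delta/4$. Put
\[
 \widetilde\psi=\psi-\beta(|x|)\,\psi_p^--\beta(|y|)\,\psi_q^- .
\]
This spinor equals $\psi_p^+$ for $|x|\le\delta/2$ and $\psi_q^+$ for $|y|\le\delta/2$, so it extends smoothly to $X^\circ$. It lies in the domain of $D$, and
\begin{equation}\label{eq.error}
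 D\widetilde\psi=-\beta'(|x|)\,\hat x\,\psi_p^--\beta'(|y|)\,\hat y\,\psi_q^- .
\end{equation}
The linear map $\psi\mapsto\widetilde\psi$ is injective: if $\widetilde\psi=0$, then $\psi_p^+$ and $\psi_q^+$ vanish, and so do $\psi_p^-$ and $\psi_q^-$ by \eqref{eq.minus}. Call its image $K_\eps$.

On the support of $\beta'$ we have $|Jx|\le2\eps^2/\delta$, which is less than $\delta/4$ for small $\eps$. The components of $\psi_p^+$ and $\psi_q^+$ are harmonic functions, so on the balls of radius $\delta/4$ they are bounded by $C\|\widetilde\psi\|$. Thus \eqref{eq.minus} and \eqref{eq.error} give
\[
 \|D\widetilde\psi\|\le C\eps^{n-1}\|\widetilde\psi\|,
\]
with $C$ independent of $\eps$. Let $\Pi$ be the orthogonal projection onto $K$. Since $D$ has discrete spectrum,
\begin{equation}\label{eq.close}
 \|\widetilde\psi-\Pi\widetilde\psi\|\le C\eps^{n-1}\|\widetilde\psi\|,\qquad\widetilde\psi\in K_\eps .
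\end{equation}
Hence $\Pi:K_\eps\to K$ is injective for small $\eps$.

\emph{Step 3: the spinor $\phi$ does not survive.} Suppose that, along a sequence $\eps\to0$, there are $\widetilde\psi_\eps\in K_\eps$ with $\Pi\widetilde\psi_\eps=\phi$. By \eqref{eq.close}, $\widetilde\psi_\eps\to\phi$ in $L^2$, hence uniformly on the two balls of radius $\delta/4$. By \eqref{eq.minus}, uniformly on the support of $\beta'$,
\[
 \eps^{1-n}\psi^-_{\eps,p}\to|x|^{1-n}\hat x\,u\,\phi(q),\qquad
 \eps^{1-n}\psi^-_{\eps,q}\to|y|^{1-n}\hat y\,u^{-1}\phi(p).
\]
We have $\langle D\widetilde\psi_\eps,\phi\rangle=0$, because $D\phi=0$. Divide this by $\eps^{n-1}$ and pass to the limit, using \eqref{eq.error} and $\hat x^2=\hat y^2=-1$:
\begin{align*}
 0={}&\int\beta'(|x|)\,|x|^{1-n}\langle u\,\phi(q),\phi(x)\rangle\,dx\\
 &+\int\beta'(|y|)\,|y|^{1-n}\langle u^{-1}\phi(p),\phi(y)\rangle\,dy .
\end{align*}
By the mean value property, and since left multiplication by $u$ is orthogonal, the right side equals
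\[
 -2\,\mathrm{vol}(S^{n-1})\,\langle u\,\phi(q),\phi(p)\rangle .
\]
This is not zero, a contradiction. So for small $\eps$ the injection $\Pi:K_\eps\to K$ is not surjective.
\end{proof}

\begin{theorem}\label{thm.invertible}
Let $X$ be a compact Dirac space of dimension $n\ge2$ with $\alpha(X)=0$. After finitely many $0$-surgeries and changes of metric, all supported in compact subsets of the regular part, its Dirac operator becomes invertible.
\end{theorem}

\begin{proof}
These operations preserve the bordism class, and hence the condition $\alpha=0$. Apply Lemma \ref{lem.flat}. If the kernel is then not zero, Lemma \ref{lem.points} and Proposition \ref{prop.handle} lower its dimension. Repeating this, we reach a zero kernel after finitely many steps.
\end{proof}

\section{The bordism theorem}\label{sec6}

We can now identify the bordism theory. We treat the real case, then the complex case, and finally discuss what the result says about index theory on singular spaces.

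\subsection{The real case}

\begin{theorem}\label{thm.main}
For every CW complex $Y$ and every $n$, the analytical index
\[
 \Ind:\OD_n(Y)\longrightarrow ko_n(Y)
\]
is an isomorphism.
\end{theorem}

\begin{proof}
Let first $Y$ be a point. For $n<0$ both groups vanish. For $n\ge0$ the index is onto $ko_n(\pt)=KO_n(\pt)$ already on smooth manifolds \cite[II.7]{LM}. Generators are given by a point, the nonbounding circle, its square and a K3 surface, multiplied by powers of a \emph{Bott manifold}, that is, a spin $8$-manifold with $\widehat A$-genus $1$.

For injectivity, let $\alpha(X)=0$. If $n\le1$, then $X$ is smooth, and it bounds because $\alpha$ is injective on $\Omega^{\mathrm{spin}}_0=\ZZ$ and on $\Omega^{\mathrm{spin}}_1=\ZZ/2$. If $n\ge2$, we may assume by Theorem \ref{thm.invertible} that $D_X$ is invertible. Then $(X,\kappa^2g)$ is gapped for small $\kappa>0$. Choose a smooth function $h$ on $[0,\infty)$, positive for $r>0$, with $h(r)=\kappa r$ near $0$ and $h(r)=1$ for $r\ge1$. By Lemma \ref{lem.prod}, $cX$ with the metric $dr^2+h(r)^2g$ is a Dirac space. Its part $r\le2$ has boundary $X$.

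Next let $Y$ be a finite complex. We use induction on its dimension $k$ and on the number of its $k$-cells, starting from the empty complex. Let $B$ be an open $k$-cell and $A$ the complement of its center. Then $B$ is contractible, $A$ retracts by deformation onto $Y\setminus B$, and $A\cap B$ is homotopy equivalent to $S^{k-1}$. Proposition \ref{prop.MV}, Definition-Proposition \ref{dp.ind} and the five lemma give the result for $Y$.

Finally, cycles and bordisms are compact. So for a general $Y$, both sides are the direct limits of their values on the finite subcomplexes.
\end{proof}

\subsection{The complex case}
In Section \ref{sec1}, replace the spin structure on $X^\circ$ by a spin$^c$ structure. The auxiliary manifolds $U$ and $V$ in charts and products remain spin. Add to a Witt family a unitary connection on the pull-back of the determinant line bundle to $V\times X^\circ$. In \eqref{eq.wedge}, require this connection to be the pull-back of the connection that belongs to the family $\gamma_L$. The gap condition now refers to the spin$^c$ Dirac operator. Let $\ODc_*$ be the resulting bordism theory.

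\begin{theorem}\label{thm.complex}
For every CW complex $Y$ and every $n$, the analytical index is an isomorphism $\ODc_n(Y)\simeq ku_n(Y)$.
\end{theorem}

\begin{proof}
We use complex Clifford algebras. Connections pull back to products, cones and level sets, so Sections \ref{sec1}, \ref{sec3} and \ref{sec4} are unchanged. Three points need an addition.

In a box of Lemma \ref{lem.freeze}, the connection form is a combination of the $du_i$ with coefficients that are smooth functions of $u_0,\dots,u_j$. It differs from the form frozen at $u=0$ by a $1$-form of norm at most
\[
 C(1+|u|/\rho)\le C'(|u|+r)/\sigma .
\]
Cutting off this difference with $\chi_\delta$ preserves \eqref{eq.BG}.

In Lemma \ref{lem.flat} we also make the connection trivial on the small balls. In a radial gauge this is a $C^0$-small change of the connection form. In Lemma \ref{lem.points} we use the real part of the Hermitian product, and $u$ becomes an odd monomial times a complex number of modulus $1$. This constant is absorbed in the trivialization near $q$, so Proposition \ref{prop.handle} applies as it stands.

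For the coefficients, $\Omega_0^{\mathrm{spin}^c}=\ZZ$ and $\Omega_1^{\mathrm{spin}^c}=0$. The powers of the complex projective line have Todd genus $1$, which gives surjectivity. The proof of Theorem \ref{thm.main} now applies.
\end{proof}

\subsection{What the index map measures}
On smooth cycles, $\Ind$ is the Atiyah--Bott--Shapiro orientation \eqref{eq.smooth}. This is the Atiyah--Singer theorem in its $K$-homological form. We can therefore resolve singularities up to bordism in two ways.

\begin{corollary}\label{cor.resolve}
Let $(X,f)$ be a cycle in a CW complex $Y$.
\begin{enumerate}[\rm (i)]
\item Some odd multiple of $(X,f)$ is bordant to a smooth cycle.
\item If $\mathsf B$ is a Bott manifold, then $\mathsf B^k\times X\to Y$ is bordant to a smooth cycle for some $k$.
\item Two additive bordism invariants of cycles in $Y$, with values in an abelian group without odd torsion, are equal if they agree on smooth cycles.
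\end{enumerate}
\end{corollary}

\begin{proof}
The map \eqref{eq.smooth} is onto after localization at $2$, by the splitting of Anderson, Brown and Peterson \cite{ABP}. With Theorem \ref{thm.main} this gives (i), and (iii) follows.

Taking the product with $\mathsf B$ multiplies the index by the Bott element, and $KO_*(Y)$ is obtained from $ko_*(Y)$ by inverting this element. By Hopkins and Hovey \cite{HH},
\[
 KO_*(Y)=\Omega^{\mathrm{spin}}_*(Y)\otimes_{\Omega_*^{\mathrm{spin}}}KO_*(\pt).
\]
So some product $\mathsf B^k\times X$ has the same index in $ko_*(Y)$ as a smooth cycle. Theorem \ref{thm.main} gives (ii).
\end{proof}

We return to the setting of \cite{DLN}. Let $Y$ be a compact conical pseudomanifold of dimension $d$, and $T^{\mathsf S}Y$ its noncommutative tangent space. The duality of \cite{DL1} identifies the group of symbols $K^0(T^{\mathsf S}Y)$ with $K_0(Y)$. Under this identification the analytical index of \cite{DLN}, which equals their topological index, is induced by the map from $Y$ to a point \cite{Le}. Theorem \ref{thm.complex} and \eqref{eq.conn} give the following.

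\begin{corollary}
For every even $n\ge d-1$ there is an isomorphism
\[
 K^0(T^{\mathsf S}Y)\simeq\ODc_n(Y).
\]
The index of the symbol class that corresponds to $[X,f]$ is the index of the Dirac operator of $X$.
\end{corollary}

Next we consider Steenrod's realization problem. The image of $[X]_{ko}$ in $H_n(X;\ZZ)$ is the fundamental class of $X$. Indeed, by Proposition \ref{prop.class} it restricts to the orientation at every regular point, and the singular set has codimension at least $2$. Hence:

\begin{corollary}
A class in $H_n(Y;\ZZ)$ is the image of the fundamental class of a compact Dirac space if and only if it lifts to $ko_n(Y)$.
\end{corollary}

The following example uses the classical method of Thom \cite{Th} and of Conner and Smith \cite{CS}. It shows that smooth manifolds and isolated singularities do not suffice in Theorem \ref{thm.main}.

\begin{example}
Let $Y=B(\ZZ/3)^3$, and let $a\in H^3(Y;\FF_3)$ be the product of the three generators of degree $1$. Let $y_1,y_2,y_3$ be their Bocksteins, and $Q_i$ the Milnor operations. Then
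\[
 Q_0Q_1Q_2\,a=\pm\det\big(y_i^{3^{j-1}}\big)_{1\le i,j\le3}\ne0 ,
\]
so this class pairs nontrivially with some $w\in H_{26}(Y;\FF_3)$.

Locally at $3$ there is a cofiber sequence $\Sigma^4ko\to ko\to H\ZZ$, and the first $k$-invariant of $ko$ reduces to $\pm Q_1$. Apply to $w$ the integral Bockstein and then the connecting map of this sequence. We obtain $\xi\in ko_{20}(Y)$ whose mod $3$ homology class $z$ satisfies $\langle Q_2a,z\rangle\ne0$.

By Theorem \ref{thm.main}, $\xi$ is represented by a Dirac space of dimension $20$. On the other hand $Q_2$ kills the Thom class of $MSO$, because $H^{17}(BSO;\FF_3)=0$. So $z$ does not come from $\Omega^{SO}_{20}(Y,\pt)$. A cycle with only isolated singularities would give such a class, after deforming the map to be constant on the cones and removing them. Every representative of $\xi$ thus has non-isolated singularities.
\end{example}

\begin{remarks}
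1) Siegel's condition on links is topological, while ours involves the metric. A purely topological or piecewise linear theory cannot extend $\alpha$. There are homotopy $9$-spheres with $\alpha\ne0$ \cite{Hi}, and they are piecewise linearly homeomorphic to the standard sphere, which bounds.

2) Our links have no spectrum in the closed interval $[-\frac12,\frac12]$, and our metrics have exactly the form \eqref{eq.wedge}. The definitions in \cite{AG2,BPR} allow the endpoints $\pm\frac12$ and lower order terms in the metric. We have not treated these variants. The argument of Section \ref{sec5} uses nothing about the singularities beyond essential self-adjointness, discreteness of the spectrum, and the finiteness of the set of components of the regular part.
\end{remarks}

\end{document}
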